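\documentclass[12pt]{article}
\usepackage{amsthm,amsmath,amsfonts,amssymb}
\usepackage[margin=2.6cm]{geometry}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\BB}{\mathcal B}
\newcommand{\CC}{\mathcal C}
\newcommand{\DD}{\mathcal D}
\newcommand{\EE}{\mathcal E}
\newcommand{\FF}{\mathcal F}
\newcommand{\KK}{\mathcal K}
\newcommand{\LL}{\mathcal L}
\newcommand{\SSS}{\mathcal S}
\newcommand{\TT}{\mathcal T}
\newcommand{\VV}{\mathcal V}
\newcommand{\bmu}{\boldsymbol\mu}
\newcommand{\brho}{\boldsymbol\rho}
\newcommand{\bN}{\boldsymbol N}
\newcommand{\av}[1]{\langle #1\rangle}
\newcommand{\no}[1]{\,{:}#1{:}\,}
\newcommand{\la}{\lessapprox}
\def\Tr{\operatorname{Tr}}
\def\dist{\operatorname{dist}}
\def\dv{\operatorname{div}}
\def\supp{\operatorname{supp}}
\newtheorem{lemma}{Lemma}
\newtheorem{theorem}[lemma]{Theorem}
\newtheorem{corollary}[lemma]{Corollary}
\newtheorem{remark}{Remark}

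\title{A First Order Phase Transition in the Thermodynamic Limit of Electrons and Nuclei}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider electrons and two species of spinless bosonic nuclei, such as $^{12}$C and $^{16}$O, with Coulomb forces and no other interaction. We prove that at every temperature, and at all sufficiently high densities, this system has a first order phase transition. The infinite volume pressure is not differentiable in the chemical potentials, and each of the two coexisting densities contains almost only one species of nuclei. The masses and charges are arbitrary and fixed, so they may take their physical values.
\end{abstract}

\section{Introduction}

Ordinary matter is described by the Schr\"odinger operator of electrons and nuclei with Coulomb interaction. Lieb and Lebowitz \cite{LL} proved that its free energy and its pressure have a thermodynamic limit. Hasler and Solovej \cite{HS} showed that the limit does not depend on the boundary conditions, and Hainzl, Lewin and Solovej \cite{HLS} developed a general existence theory.

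A main reason for taking the thermodynamic limit is that phase transitions can occur only there. To our knowledge, it has not been shown that the Lieb--Lebowitz pressure has any phase transition at positive temperature. The atomic and molecular regimes studied in \cite{Fe,CLY,GSch} are separated only in a limit of vanishing temperature and density. Transitions in the continuum have been proved for specially chosen interactions: Widom--Rowlinson mixtures \cite{Ru,CP}, Kac potentials \cite{LMP}, saturated interactions \cite{DR}, and recently certain radial pair potentials \cite{OA}. These proofs work with positive weights on configurations or paths, which electrons do not provide.

In this work we prove that a mixture of two kinds of spinless nuclei with electrons has a first order demixing transition at high density. There is no background charge, no cutoff, no symmetry between the species, and no condition on the mass ratios.

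The mechanism is as follows. At high electron density $\rho$, the Fermi and exchange energies do not depend on the composition of the nuclei. The first term that does is the zero point energy of the nuclei, of order $\rho^{5/4}$. For one species in a uniform background it was found by Foldy \cite{Fo} and established by Lieb and Solovej \cite{LS,So}. For two species it is strictly concave in the composition, which favours separation. That zero point motion can separate isotopes is an old idea \cite{Pr}.

An asymptotic expansion cannot prove a singularity, since any error proportional to the volume could hide a smooth crossover. We need errors proportional to the area of the interfaces, on all length scales, with a constant smaller than the surface tension. The surface tension is of order $\rho^{9/8}$, whereas a Dirichlet wall costs $\rho^{4/3}$. Our main tool is therefore a sharp form of independence of boundary conditions. Two states with the same composition near a surface can be glued along it at a cost much smaller than the surface tension (Lemma \ref{lem:glue}). This leads to a Peierls argument without symmetry. It is in the spirit of \cite{PS}, but needs neither a cluster expansion nor a spectral gap.

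Several ingredients are borrowed. We use the decomposition of the Coulomb potential into balls \cite{FL,HSe}, the treatment of Bogoliubov's approximation in \cite{LS,LNSS}, the projection trick of \cite{HKL}, the interface estimate of \cite{Mo}, De Giorgi's choice of a good layer, and Agmon's exponential weights \cite{Ag}. Our bound for the electrons is a local relative of the estimates in \cite{GSo,HPR}; see \cite{GMB} for the much finer expansion of the jellium energy. Screening a boundary by correcting the electric field is familiar from \cite{SS}.

Section \ref{sec:model} contains the model and the results, and Section \ref{sec:proofs} the proofs.

\section{Model and Statement of Results}\label{sec:model}

The electrons (species $0$) are fermions with two spin states, charge $-1$ and kinetic energy $-\Delta$. The nuclei of species $a=1,2$ are spinless bosons with integer charge $z_a\ge1$, mass $M_a>0$ and kinetic energy $-\kappa_a\Delta$, where $\kappa_a=1/M_a$. We assume only that
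\[
(z_1,M_1)\ne(z_2,M_2).
\]
On the Fock space over a cube $\Lambda$ of side $L$, with Dirichlet conditions, let
\[
H=-\sum_k\kappa_{(k)}\Delta_{x_k}+\sum_{k<l}\frac{q_kq_l}{|x_k-x_l|}.
\]
Here $q_k$ and $\kappa_{(k)}$ are the charge and the inverse mass of the $k$-th particle. With $\bN=(N_0,N_1,N_2)$ and $\bmu\in\R^3$, the pressure at temperature $T$ is
\[
p(T,\bmu)=\lim_{L\to\infty}TL^{-3}\log\Tr e^{-(H-\bmu\cdot\bN)/T}.
\]
For $T=0$ it is the limit of $-L^{-3}\inf\operatorname{spec}(H-\bmu\cdot\bN)$. By \cite{LL} these limits exist. The canonical free energy density $f(T,\brho)$ also exists and is convex on the cone $P$ of neutral densities, $\rho_0=z_1\rho_1+z_2\rho_2$, and
\begin{equation}\label{legendre}
p(T,\bmu)=\sup_{\brho\in P}\big(\bmu\cdot\brho-f(T,\brho)\big).
\end{equation}
The equilibrium densities at $(T,\bmu)$ are the subgradients of $p(T,\cdot)$ at $\bmu$. They are neutral by (\ref{legendre}).

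\begin{theorem}\label{thm}
There are $c>0$ and $\rho_*<\infty$, depending only on the masses and charges, with the following property. For every $\bar\rho\ge\rho_*$ and every $0\le T\le\bar\rho^{1/16}$ there is a $\bmu$ at which $p(T,\cdot)$ has two subgradients $\brho^{(1)},\brho^{(2)}$ with
\[
|z_1\rho^{(1)}_1-\bar\rho|+z_2\rho_2^{(1)}\le\bar\rho^{1-c},\qquad
z_1\rho_1^{(2)}+|z_2\rho^{(2)}_2-\bar\rho|\le\bar\rho^{1-c}.
\]
In particular, $p(T,\cdot)$ is not differentiable at $\bmu$.
\end{theorem}

\begin{corollary}\label{cor}
The free energy $f(T,\cdot)$ is affine on the open segment between $\brho^{(1)}$ and $\brho^{(2)}$.
\end{corollary}

\begin{remark}{\rm
By \cite{HS} and Remark 1 there, the same statements hold for Neumann, periodic and elastic boundary conditions.}
\end{remark}

\begin{remark}{\rm
The threshold $\rho_*$ is very large. It lies beyond the densities at which the nonrelativistic model is physically accurate, so the theorem is a statement about the Hamiltonian $H$. It says nothing about melting or boiling.}
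\end{remark}

\section{Proofs}\label{sec:proofs}

We first deduce the corollary. In Subsection \ref{ss:thm} we prove the theorem from five lemmas, whose proofs occupy Subsections \ref{ss:window}--\ref{ss:glue}.

\subsection{Proof of Corollary \ref{cor}}

By (\ref{legendre}), the closure of $f(T,\cdot)$ is the Legendre transform of $p(T,\cdot)$. It therefore equals $\bmu\cdot\brho-p(T,\bmu)$ on the convex set of subgradients at $\bmu$. The open segment lies in the relative interior of $P$, where $f$ agrees with its closure. \qed

\subsection{Proof of Theorem \ref{thm}}\label{ss:thm}

We assume $T>0$ until the end of the proof.

\paragraph{Scales.} Write $\bar\rho=(4\pi)^3R^4$. Measure lengths in units of $(4\pi R)^{-1}$ and energies in units of $(4\pi R)^2$. Then the density is $R$, the temperature satisfies $T\le R^{-7/4}$, and the pair potential is $gq_kq_lG$ with
\[
g=1/R,\qquad G(x)=1/(4\pi|x|).
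\]
Let $k_F=(3\pi^2R)^{1/3}$ and
\[
r_0=R^\alpha,\quad r=r_0^2,\quad\lambda=R^{1/3},\quad\LL=R^\varepsilon,\quad K=\LL^A,\quad\ell=KR^{1/2}.
\]
We write $X\lesssim Y$ for $X\le CY$, with $C$ independent of $R$ and $L$. We write $X\la Y$ for $X\lesssim\LL^{C}Y$, \emph{with an exponent independent of $A$ and $\varepsilon$}. The parameters are chosen in the following order:
\begin{itemize}
\item $\alpha$ is so small that each of the finitely many powers $r^C$ below is at most $R^{1/100}$;
\item $A$ is large compared with all exponents hidden in $\la$;
\item $\varepsilon$ is so small that $K^{10}\le r_0$;
\item $R$ is large, and finally $L\to\infty$.
\end{itemize}
A quantity is \emph{negligible} if it is $O(R^{-n})$ for every $n$.

The \emph{blocks} are the cubes $\ell(i+[0,1)^3)$, $i\in\Z^3$, and $\Lambda$ is a union of blocks. Distances between blocks are taken in the maximum norm of $\Z^3$, and ``near'' means within distance $5$. Let $\sum_iw_i=1$ be a partition of unity by translates of a function $w_0\ge0$, smooth on the scale $\ell$, with $w_i$ supported within $\ell/20$ of the block $i$.

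We denote the field operators by $\psi=\psi_0,\psi_1,\psi_2$. The particle numbers in a set, or weighted by a function, are $N_a(\cdot)$, with sum $N(\cdot)$. The kinetic energy in a set $B$ is $\TT(B)=\sum_a\kappa_a\int_B\nabla\psi_a^*\cdot\nabla\psi_a$, where $\kappa_0=1$. We put
\[
\rho_e=\psi^*\psi-R,\quad\rho_n=\sum_{a=1,2}z_a\psi_a^*\psi_a-R,\quad\rho=\rho_n-\rho_e,\quad m_{a,i}=\frac{z_aN_a(w_i)}{R\ell^3}.
\]
A state is \emph{regular} at a block if $\av{N(B)^n}\le C_nR^{2n}$ for all $n$ and all balls $B$ of radius $\lambda$ that meet the block. The constants $C_n$ are independent of $R$.

\paragraph{Three standard tools.} All our states commute with the parity of $N_0$.

\emph{Localization} (see \cite{HLS}). If $\psi^{(k)}$ are the fields of different systems and $\sum_k|\chi_k|^2=1$, then $\sum_k\chi_k\psi^{(k)}$ is again a field, and so defines a state. If all systems but one are in the vacuum, we obtain the $\chi$-localized state. Its normal ordered moments are those of $\chi\psi$.

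\emph{Entropy.} The entropies of the restrictions $\omega_B$ of a state are strongly subadditive and obey the triangle inequality \cite{LR,AM}. If $B$ is a ball of radius at least $1$ or a union of blocks, comparison with the free Neumann gas gives
\begin{equation}\label{entropy}
S(\omega_B)\lesssim\av{\TT(B)+N(B)}+|B|.
\end{equation}

\emph{Weak measurement.} Let $Y=\sum_kf(x_k)$, where $f$ may depend on the species. The measurement with Kraus operators $(2\pi)^{-1/4}e^{-(y-Y)^2/4}$ returns $Y$ plus an independent standard Gaussian variable. Averaged over the outcome, it is a mixture of the gauge transformations $e^{iuY}$, with $u$ centred of variance $1/4$. So it preserves the distribution of positions, does not decrease the entropy of any restriction, and adds $\frac14\sum_k\kappa_{(k)}|\nabla f(x_k)|^2$ to the kinetic energy.

\paragraph{The chemical potentials.} With $\Psi(x)=x-\log(1+x)$, Foldy's energy is
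\begin{equation}\label{foldy}
I(\theta_1,\theta_2)=-\frac1{4\pi}\int_\R du\int_{\R^3}\frac{dk}{(2\pi)^3}\,
\Psi\Big(\sum_{a=1,2}\theta_a\frac{2z_a\kappa_a}{\kappa_a^2|k|^4+u^2}\Big).
\end{equation}
It is locally Lipschitz on $[0,\infty)^2$. Let $I_1=I(1,0)$ and $I_2=I(0,1)$. We have $\Psi''>0$, and the two fractions in (\ref{foldy}) are different functions. Hence
\begin{equation}\label{concave}
I(\theta_1,\theta_2)\ge\theta_1I_1+\theta_2I_2+c\,\theta_1\theta_2\qquad\text{if }\theta_1+\theta_2=1.
\end{equation}
We look for the transition along the segment $0\le t\le1$ given by
\[
H_t=H-k_F^2N_0-g\sum_{a=1,2}z_a(I_a-t_a)N_a,\qquad t_1=(1-t)K^{-3/2},\quad t_2=tK^{-3/2}.
\]
We write $F_t(\omega)=\av{H_t}_\omega-TS(\omega)$. The minimal free energy of a Hamiltonian $H'$ in $\Lambda$ is denoted by $F(H')$.

\paragraph{The local energy.} A radial function $v$ that decays at infinity can be written as \cite{FL,HSe}
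\begin{equation}\label{balls}
v(x)=\int_0^\infty|B_s(0)\cap B_s(x)|\,\nu(s)\,ds,\qquad\nu(s)=-\frac4\pi\Big(\frac{v''(x)}x\Big)'\Big|_{x=2s}.
\end{equation}
Let $\eta$ be a standard radially decreasing mollifier of radius $r_0$, and take $v=G-\eta*G*\eta$. By Newton's theorem,
\[
\frac{v''(x)}x=\frac{(\eta*\eta)(x)}x+\frac1{2\pi x^4}\int_{|y|>x}\eta*\eta ,
\]
which is decreasing. Thus $0<\nu(s)\lesssim s^{-5}$ for $s<r_0$, and $\nu(s)=0$ for $s>r_0$. The remaining part of the interaction is expressed through the field $E=-\nabla G*\eta*\rho$, which satisfies $\dv E=\eta*\rho$.

A \emph{window} $Q=Q(x)$ is the cube of side $r$ centred at $x$. Let $Q'$ be the concentric cube of side $r-2r_0$. Put $\theta_a=gz_aN_a(Q)/r^3$ and $\theta=\theta_1+\theta_2$. Let $N_+$ be the number of nuclei in $Q$ outside the constant function of $Q$. For a weight $0\le\varpi(s)\le1$, define
\begin{align*}
\VV[\varpi]&=\frac g2\frac{|Q|}{|Q'|}\int\varpi(s)\nu(s)\,ds\int_{Q'}\no{\rho_n(B_s(y))^2}dy,\\
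H_Q&=\TT_n+\VV[1]-r^3(I_1\theta_1+I_2\theta_2).
\end{align*}
Here the colons denote normal ordering, and $\TT_n$ is the nuclear part of $\TT(Q)$.

\begin{lemma}\label{lem:window}
We have
\begin{equation}\label{win1}
H_Q+Cr^3/r_0\gtrsim r^{-2}N_++r^3\min(\theta_1,\theta_2)+r^3|\theta-1|,
\end{equation}
\begin{equation}\label{win2}
R(\sqrt\theta-1)^2\le r^C(H_Q+r^3),\qquad-CR^{1/3}r^3\theta\le\VV[\varpi]\le2H_Q+r^3.
\end{equation}
\end{lemma}

Let $\av\cdot_0$ denote the free Fermi sea of density $R$, and $p_0$ its pressure. Then $H_t=\int_{\R^3}(h(x)-\text{const})\,dx$, where $h=h_e+h_n+\frac g2|E|^2+h_1$ and
\begin{align*}
h_e&=\nabla\psi^*\cdot\nabla\psi-k_F^2\psi^*\psi+p_0,\qquad
h_n=r^{-3}H_{Q(x)}+g\sum_{a=1,2}t_az_a\psi_a^*\psi_a,\\
h_1&=\frac g2\int\Big[\no{\rho_e(B)^2}-\av{\no{\rho_e(B)^2}}_0-2\rho_e(B)\rho_n(B)\Big]_{B=B_s(x)}\nu(s)\,ds\\
&\qquad-\frac g2(\eta*G*\eta)(0)\sum_kq_k^2\delta(x-x_k).
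\end{align*}
For a set $D$ of blocks we put
\[
\EE_\omega(D)=\sum_{i\in D}\int w_i\av h_\omega,\qquad\FF_\omega(D)=\EE_\omega(D)-TS(\omega_D).
\]

Let $0\le f\le1$ be smooth on the scale $\ell$ and supported in boundedly many regular blocks. Then
\begin{equation}\label{bly}
\int f\av{h_e}\ge-CR\ell=-CK^{-2}\ell^3.
\end{equation}
Indeed, the momentum distribution of $\sqrt f\psi$ is at most $2(2\pi)^{-3}\int f$, and moving $\sqrt f$ through the gradient costs $O(\ell^{-2})$ per electron.

For a state that is regular near $i$, we define the \emph{excess}
\[
e_i=\ell^{-3}\int w_i\av{h_e+h_n+\tfrac g2|E|^2}+CK^{-2}.
\]
By (\ref{win1}) and (\ref{bly}), we can choose $C$ so that $e_i\ge K^{-2}$ and $e_i$ dominates each of its three parts.

A function $W$ of the configuration is \emph{admissible} if adding one particle changes it by at most a fixed constant. A block is \emph{interior} if its distance to $\Lambda^c$ exceeds $L^{9/10}$.

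\begin{lemma}\label{lem:apriori}
For large $L$, uniformly in admissible $W$, the Gibbs state of $H_t+W$ is regular and has $e_i\le R^C$ near all interior blocks. Moreover $\av N\lesssim RL^3$, and the mean number of particles outside the interior blocks is $o(L^3)$.
\end{lemma}

\begin{lemma}\label{lem:el}
Let the state be regular near $i$, and put $e=\sum_{|j-i|\le1}e_j$. The term $|E|^2$ may be omitted from these $e_j$.
\begin{itemize}
\item[(a)] $|\int w_i\av{h_1}|\le\ell^3(K^{-2}+R^{-1/10}e)$.
\item[(b)] For $1\le s\lesssim\LL\lambda$ there is a function $\Upsilon_s$ such that $\av{\rho_e(f)^2}\le\Upsilon_s(y)$ whenever $|f|\le1_{B_s(y)}$, and $\int w_i\Upsilon_s\la\ell^3(Rs^3+R^{2/3}s^5e)$.
\end{itemize}
\end{lemma}

The next lemma is the central estimate.

\begin{lemma}[Gluing]\label{lem:glue}
Let $\Z^3=\DD\cup\SSS\cup\DD'$ be a partition with $\dist(\DD,\DD')>20$, such that $\DD\cup\SSS$ lies inside $\Lambda$. The set $\DD$ may be empty. Let $\partial$ be the set of blocks within distance $2$ of $\SSS$ and $12$ of $\DD$, and define $\partial'$ in the same way from $\DD'$. Let $\omega$ be a state of finite energy in some cube, regular near $\partial$. Let $\omega'$ be such a state in $\Lambda$, regular near $\partial'$. For $\{a,b\}=\{1,2\}$ put
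\[
\CC=\ell^3\Big[(K^{-2}+t_a)|\SSS|+\sum_{i\in\partial}\Big(e_i(\omega)+\frac{\av{m_{b,i}}_\omega}K\Big)+\sum_{i\in\partial'}\Big(e_i(\omega')+\frac{\av{m_{b,i}}_{\omega'}}K\Big)\Big].
\]
Then, with a number $1\le C_1\la1$,
\[
F(H_t)\le\av{H_t}_{\omega'}-\EE_{\omega'}(\DD\cup\SSS)-TS(\omega'_{\DD'})+\FF_\omega(\DD)+C_1\CC+\sum_{i\notin\SSS}k_in_i.
\]
Here $R\ell^3n_i$ is the mean particle number of the block $i$, in $\omega$ if $i\in\DD$ and in $\omega'$ if $i\in\DD'$. The numbers $k_i\ge0$ do not depend on the states, and
\[
\sum_ik_i\lesssim|\SSS|,\qquad k_i\lesssim|\SSS|\dist(i,\SSS)^{-3}.
\]
\end{lemma}

We now fix
\[
M=\lceil\LL C_1\rceil,\qquad\tau=(\LL C_1M^3)^{-3},\qquad\sigma=\tau^{2/3}/K.
\]
Then $M\la1$, $1/\tau\la1$, and $C_1M^3\tau/K=\sigma/\LL$.

In a given configuration, call the block $i$ \emph{good of type $a$} if
\[
m_{1,i}+m_{2,i}\ge\tfrac12\qquad\text{and}\qquad\sum_{|j-i|\le1}m_{b,j}\le\tau\quad\text{for }b\ne a.
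\]
All other blocks are \emph{bad}. Neighbouring good blocks have the same type. Choose a function $0\le\beta_i\le1$ of these $m$'s, with Lipschitz constant $C/\tau$, that equals $1$ if $i$ is bad. We require it to vanish unless $m_{1,i}+m_{2,i}\le3/4$ or $\sum_{|j-i|\le1}m_{b,j}\ge\tau/2$ for both values of $b$.

\begin{lemma}\label{lem:interface}
If the state is regular near $i$, then $\sigma\av{\beta_i}\lesssim\sum_{|j-i|\le3}e_j$.
\end{lemma}

Bounds on free energies are turned into probabilities by the following thermal version of Agmon's estimate.

\begin{lemma}\label{lem:tilt}
Let $T\le1$, and let $\omega$ be the Gibbs state of $H'=H_t+W$. Let $X$ and $W_X$ be admissible, with $W_X\ge\frac14\sum_k\kappa_{(k)}|\nabla_kX|^2$. Then
\[
\log\av{e^X}_\omega\le F(H')-F(H'-X-W_X).
\]
\end{lemma}

\begin{proof}
Let $Z=\av{e^X}_\omega$. The states $\omega_1=e^{X/2}\omega e^{X/2}/Z$ and $\omega_2=\omega^{1/2}e^X\omega^{1/2}/Z$ have the same entropy. The IMS formula gives $\av{H'}_{\omega_1}\le\av{H'}_{\omega_2}+\av{W_X}_{\omega_1}$.

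Let $\mathbb P$ be the distribution of positions in $\omega$. The map $u\mathbb P\mapsto\omega^{1/2}u\,\omega^{1/2}$ is a channel. Hence the relative entropy satisfies $0\le S(\omega_2|\omega)\le\av X_{\omega_1}-\log Z$. Since $T\le1$,
\[
\av{H'}_{\omega_1}-TS(\omega_1)\le F(H')+TS(\omega_2|\omega)+\av{W_X}_{\omega_1}\le F(H')+\av{X+W_X}_{\omega_1}-\log Z.
\]
Now use $\omega_1$ as a trial state for $H'-X-W_X$.
\end{proof}

\paragraph{Step 1. Reference states.} Let $\omega^t$ be the Gibbs state of $H_t$. Let $S_i$ be the conditional entropy of the block $i$, given all lexicographically earlier blocks. By strong subadditivity, for every set $D$ of blocks,
\begin{equation}\label{chain}
S(\omega^t)-S(\omega^t_{D^c})\le\sum_{i\in D}S_i\le S(\omega^t_D).
\end{equation}
By (\ref{entropy}), $T$ times the entropy of a regular block is $\lesssim R^{-1/12}\ell^3(1+\sum_{|j-i|\le1}e_j)$. This also bounds $T|S_i|$.

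For each $t$, fix a sequence $L\to\infty$ along which the averages over the interior blocks of
\[
e_i,\qquad\av{m_{a,i}},\qquad\ell^{-3}\big(\EE_{\omega^t}(\{i\})-TS_i\big)
\]
converge. Call the limits $\bar e(t)$, $\bar m_a(t)$ and $\phi(t)$. By Lemma \ref{lem:apriori}, the numbers $R\bar m_a(t)/z_a$ are limits of mean densities. So they are the nuclear components of a subgradient of the pressure. By (\ref{win1}), $|\bar m_1+\bar m_2-1|\lesssim\bar e$.

We apply Lemma \ref{lem:glue} with a reference state as one of the two states. We average over the translations of the reference state that keep the sets in its interior, and let its cube grow. With (\ref{chain}), the choice $\omega'=\omega^t$ gives
\begin{equation}\label{G1}
\FF_\omega(\DD)\ge\ell^3\phi(t)|\DD\cup\SSS|-2C_1\CC,
\end{equation}
provided $\omega$ is also regular on $\DD$. Putting instead $\omega^{t'}$ inside and $\omega$ outside gives
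\begin{equation}\label{G2}
F_t(\omega)-F(H_t)\ge\FF_\omega(\DD\cup\SSS)-\ell^3\big[\phi(t')+K^{-3/2}(t-t')(\bar m_2-\bar m_1)(t')\big]|\DD|-2C_1\CC.
\end{equation}
In both formulas the terms of $\CC$ that belong to the reference state are replaced by their averages.

We use (\ref{G2}) only when $\omega$ is as in Lemma \ref{lem:apriori} and $\SSS$ lies within $2M$ blocks of the cube $\Lambda_0$, which consists of the blocks at distance at least $L/K$ from $\Lambda^c$. In all these cases $\sum k_in_i\lesssim K^3|\SSS|$, and this term has been absorbed in $\CC$.

Take $\DD=\emptyset$ in (\ref{G1}) and let $\SSS$ be a huge cube. Together with Lemma \ref{lem:el}(a) this gives
\begin{equation}\label{ebar}
|\phi(t)|+\bar e(t)\la K^{-2}+\min(t_1,t_2)\lesssim K^{-3/2}.
\end{equation}
Next let $\DD$ be a huge cube, $\SSS$ a layer of thickness $20$, and $\omega$ a translate of $\omega^{t'}$. After averaging,
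\begin{equation}\label{lip}
|\phi(t)-\phi(t')|\le2K^{-3/2}|t-t'|.
\end{equation}

Call $t$ \emph{$a$-pure} if $\bar m_b(t)\le3\tau$ for $b\ne a$. Since $t_b\bar m_b\le\bar e$, (\ref{ebar}) shows that $t=0$ is $2$-pure and $t=1$ is $1$-pure.

\medskip\noindent
{\bf Claim.} \emph{Let $t_-<t_+$, where $t_-$ is $2$-pure and $t_+$ is $1$-pure. If $\phi(t_+)\le\phi(t_-)$, then $t=t_+-(t_+-t_-)/20$ is $1$-pure.}
\medskip

If instead $\phi(t_+)>\phi(t_-)$, exchanging the names of the species shows that $t_-+(t_+-t_-)/20$ is $2$-pure. So the Claim produces nested intervals shrinking to a point $t_*$, which is a limit of both $1$-pure and $2$-pure points. Limits of subgradients are subgradients, and $\tau\le R^{-3\varepsilon}$. This proves the theorem for $T>0$.

As $T\to0$, we have $p(T,\cdot)\to p(0,\cdot)$ locally uniformly, by (\ref{entropy}) and stability of matter. The points $t_*$ and the two subgradients stay bounded, so the case $T=0$ follows along a subsequence.

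It remains to prove the Claim. Put $\delta=K^{-3/2}(t_+-t_-)$. This number can be arbitrarily small compared with any power of $R$.

\paragraph{Step 2. The Peierls estimate.} A \emph{contour} consists of sets $\BB\ne\emptyset$ and $D$ of blocks in $\Lambda_0$, an outer type $a$ and an inner type $b\ne a$. We require that each nearest neighbour pair leaving $D$ has an endpoint in $\BB$. Let $\Gamma_j$ be the set of blocks within distance $j$ of $\BB$. Put $m_i^*=m_{a,i}$ for $i\in D$, and $m_i^*=m_{b,i}$ for $i\notin D$.

We claim that, for a small constant $c_0>0$,
\begin{equation}\label{peierls}
\av{e^X}_{\omega^t}\le1,\qquad X=\ell^3\Big[c_0\sigma\sum_{i\in\BB}\big(\beta_i-\tfrac14\big)-\frac{2C_1}K\sum_{i\in\Gamma_M\setminus\BB}m_i^*+\delta Y\Big].
\end{equation}
Here we may always take $Y=-C|D|$. If $b=2$, we may also take
\begin{equation}\label{Y}
Y=\sum_{i\in D}\Big(\frac{19}{20}(m_{2,i}-m_{1,i})-\frac1{10}\Big).
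\end{equation}

The function $X$ is admissible. Its gradient with respect to a particle is $\la(R\ell)^{-1}$, and vanishes unless the particle is near $\Gamma_M$. So Lemma \ref{lem:tilt} applies with a $W_X$ whose mean in regular states is at most $|\BB|$. It suffices to show that the Gibbs state $\omega$ of $H_t-X-W_X$ satisfies
\[
F_t(\omega)-F(H_t)\ge\av X_\omega+|\BB|.
\]

Let $A_j=\sum_{i\in\Gamma_j}e_i(\omega)$. By Lemma \ref{lem:apriori}, $K^{-2}|\BB|\le A_j\le R^C|\BB|$ for $j\le M$. Hence there is a $j\in[30,M-3]$ with
\begin{equation}\label{layer}
A_{j+2}-A_{j-22}\le A_j/(8C_1).
\end{equation}
Otherwise $A_M/A_0$ would exceed $e^{c\LL}$.

We now apply two inequalities, in each case with $\SSS$ the layer of thickness $20$ next to the given set:
\begin{itemize}
\item (\ref{G1}) at the $b$-pure one of $t_\pm$, with $\DD=D\setminus\Gamma_j$ and with $b$ as the majority species;
\item (\ref{G2}) with $t'$ the $a$-pure one of $t_\pm$, with $\DD'=D^c\setminus\Gamma_j$ and with $a$ as the majority species.
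\end{itemize}
The blocks of $\omega$ that enter $\CC$ lie in $\Gamma_{j+2}\setminus\Gamma_{j-22}$. They are inside $D$ in the first case and outside $D$ in the second. By (\ref{ebar}) and purity, the other terms of $C_1\CC$ are at most
\[
CC_1M^3(\tau/K+\LL^CK^{-3/2})\ell^3|\BB|\lesssim\sigma\ell^3|\BB|/\LL.
\]

By subadditivity, $\FF_\omega(D\cup\Gamma_j)\ge\FF_\omega(D\setminus\Gamma_j)+\FF_\omega(\Gamma_j)$. By Lemma \ref{lem:el}(a) and (\ref{layer}),
\[
\FF_\omega(\Gamma_j)\ge\ell^3\big(\tfrac34A_j-CK^{-2}|\Gamma_j|\big).
\]
Changing the parameter from $t_\pm$ to $t$ adds $K^{-3/2}(t-t_\pm)\ell^3\av{m_{2,i}-m_{1,i}}$ to the energy of each block. In the volume terms we may replace all the sets by $D$, at a cost $\la K^{-3/2}\ell^3|\BB|$. These terms then add up to at least $\ell^3\delta\av Y$. For the first choice of $Y$ this follows from (\ref{lip}) and regularity. For the second it follows from $\phi(t_+)\le\phi(t_-)$ and $\bar m_1\le2$. Altogether,
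\[
F_t(\omega)-F(H_t)\ge\ell^3\Big[\frac12A_j-\frac{2C_1}K\sum_{i\in\Gamma_M\setminus\BB}\av{m_i^*}+\delta\av Y-\frac{C\sigma}\LL|\BB|\Big].
\]
Lemma \ref{lem:interface} now gives (\ref{peierls}).

\paragraph{Step 3. Counting contours.} Sample a configuration from $\omega^t$. Declare the boundary blocks of $\Lambda_0$ to be bad. Give type $1$ to the bad blocks and to all blocks outside $\Lambda_0$. Link two bad blocks of $\Lambda_0$ if their distance is at most $2M$, and let $\BB$ be a connected component.

Consider the nearest neighbour pairs of different type that have an endpoint in $\BB$. Every elementary square of $\Z^3$ contains an even number of them. So they form the boundary of a unique finite set $D(\BB)\subset\Lambda_0$. The set $\Gamma_M$ is connected and contains no other pairs of different type. Hence on $\Gamma_M$ the type has one value $b$ in $D(\BB)$ and the other value $a$ outside. This defines a contour, for which $m_i^*\le\tau$ on $\Lambda_0\cap\Gamma_M\setminus\BB$. The set of blocks of type $2$ is the symmetric difference of all the sets $D(\BB)$.

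Call $\BB$ \emph{small} if its diameter is at most $L_0=c_1\sigma/\delta$, and \emph{large} otherwise. Note that $L_0\ge1$, and that the component containing the boundary of $\Lambda_0$ is large when $L$ is large.

A small component has $|D(\BB)|\lesssim L_0|\BB|$. Take $Y=-C|D|$ and $c_1$ small. Then $X\ge\frac12c_0\sigma\ell^3|\BB|\ge2R|\BB|$ whenever this contour occurs. By (\ref{peierls}), it occurs with probability at most $e^{-2R|\BB|}$. There are at most $M^{Cn}$ connected contours with $|\BB|=n$ for which $D\cup\BB$ contains a given block.

Let $O$ be the set of blocks of $\Lambda_0$ that are bad or lie in $D(\BB)$ for a small $\BB$. Let $V$ be the number of blocks in $\Lambda_0$. The last estimate, Lemma \ref{lem:interface} and (\ref{ebar}) give
\[
\av{|O|}\la K^{-1/2}V.
\]

Now let $\BB^*$ be the union of the large components, and $D^*$ the symmetric difference of their sets $D(\BB)$. A small $D(\BB)$ cannot meet the $M$-neighbourhood of a large component, since it would then contain all of it. So $(\BB^*,D^*)$ is a contour with $b=2$, and again $m_i^*\le\tau$ on the good blocks of its $\Gamma_M$.

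A large component has at least $L_0/2M$ blocks. The sum of $e^{-R|\BB^*|}$ over all possible pairs $(\BB^*,D^*)$ is therefore at most $e^{V/L_0}$. Let $X^*$ be the function $X$ of the pair that actually occurs, with $Y$ as in (\ref{Y}). Jensen's inequality and (\ref{peierls}) give
\[
\av{X^*-R|\BB^*|}\le V/L_0.
\]
Each block in $D^*\setminus O$ is good of type $2$, and contributes at least $1/4$ to $Y$. The boundary of $\Lambda_0$ contributes $o(V)$ to the mean of $X^*$. Hence
\[
\ell^3\delta\Big\langle\frac14|D^*|-\sum_{i\in O}(1+m_{1,i})\Big\rangle\le\frac{V\delta}{c_1\sigma}+o(V).
\]
The factor $\delta$ cancels. By regularity and the Schwarz inequality, $\av{|D^*|}\la K^{-1/4}V$ for large $L$.

All blocks of $\Lambda_0$ outside $O\cup D^*$ are good of type $1$. A second use of the Schwarz inequality gives $\bar m_2(t)\le\tau+\LL^CK^{-1/8}\le3\tau$. This proves the Claim and the theorem. \qed

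\subsection{Proof of Lemma \ref{lem:window}}\label{ss:window}

We fix the numbers $N_1,N_2$ of nuclei in $Q$. We have $\no{\rho_n(B)^2}\ge-C(N_1+N_2)(B)\min(1,R|B|)$. Integration gives the lower bound on $\VV[\varpi]$ in (\ref{win2}).

The main step is to show that, for $\theta\le2$,
\begin{equation}\label{bog}
\TT_n+\VV[\varpi]\ge cr^{-2}N_++r^3\big(I(\theta_1,\theta_2)-C/r_0\big)-R^{-1/7}R(\theta-1)^2.
\end{equation}

\emph{Localization in $N_+$.} The operator $\VV[\varpi]+CR^{1/3}r^3$ is nonnegative and changes $N_+$ by at most $2$. By Hardy's inequality it is at most $r^C(R+\TT_n)$. Localize with two smooth functions of $N_+/R^{2/3}$. As in \cite{LNSS}, the double commutator formula bounds the error by $r^CR^{-4/3}(R+\TT_n)$. Where $N_+\ge R^{2/3}/2$, the gap $\TT_n\gtrsim r^{-2}N_+$ already gives (\ref{bog}). So we may assume $N_+\le R^{2/3}$.

\emph{Reduction to a quadratic Hamiltonian.} Write $\VV[\varpi]=\frac g2\iint v_Q\no{\rho_n\rho_n}$. The kernel satisfies $0\le v_Q\le(1+C/r_0)G$, both pointwise and as a form. Decompose $\psi_a=|Q|^{-1/2}c_a+b_a$, where $c_a$ belongs to the constant function. Then
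\[
\rho_n=R(\theta-1)+O(N_+)+X+Y,\qquad X=\sum_az_a\sqrt{N_a/|Q|}\,(d_a+d_a^*),\quad Y=\sum_az_ab_a^*b_a,
\]
where $d_a=c_a^*b_a/\sqrt{N_a}$. A species with $N_a=0$ is omitted.

The term $\no{YY}$ of the interaction is nonnegative, and at most $r^CgN_+\TT_n\le r^CR^{-1/3}\TT_n$. By the Schwarz inequality with the kernel $v_Q\ge0$, the term $\no{XY}$ is then bounded by $r^CR^{-1/6}\TT_n$. The remaining terms that contain $Y$ or $O(N_+)$ are bounded by
\[
r^Cg\big(R|\theta-1|N_++N_+^2+R^{1/2}(N_++1)^{3/2}\big)\lesssim r^CR^{-1/6}\big(\TT_n+R(\theta-1)^2+1\big).
\]
Reordering the operators $c_a$ produces terms of the same kind and a constant $O(r_0^2)$.

We are left with
\[
\sum_a\int d_a^*\,\mathsf K\,d_a+\frac g2\iint v_Q\no{(R(\theta-1)+X)(R(\theta-1)+X)},
\]
normal ordered in $d$. Here $\mathsf K=(1-1/r_0)\kappa_a(-\Delta_{\rm N}-r^{-2})$ acts on functions of mean zero. We have set aside $\TT_n/r_0+cr^{-2}N_+$, which absorbs the errors proportional to $\TT_n$.

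\emph{The quadratic Hamiltonian.} It suffices to consider finitely many Neumann modes. Let $\mathsf W_{ab}=\sqrt{z_a\theta_az_b\theta_b}\,v_Q$, and let $\mathsf S>0$ solve $\mathsf{SKS}=\mathsf K+2\mathsf W$. The classical symbol of our operator is nonnegative. So it is a nonnegative constant plus $\|Z\|^2$, where
\[
Z=\tfrac12\mathsf K^{1/2}\big((\mathsf S+1)d+(\mathsf S-1)d^*\big)+\text{const}.
\]
The operators $d$ commute with each other, and $[d(f),d^*(f)]\le\|f\|^2$. Hence $\no{Z^*Z}$ is at least
\[
-\frac14\Tr(\mathsf S-1)\mathsf K(\mathsf S-1)=\frac12\Tr(\mathsf{KS}-\mathsf K-\mathsf W)=-\frac1{4\pi}\int_\R\Tr\Psi(\Pi_u^{1/2}\mathsf W\Pi_u^{1/2})\,du,
\]
with $\Pi_u=2\mathsf K/(\mathsf K^2+u^2)$. The last identity follows from $\int_\R\log\frac{u^2+x^2}{u^2+y^2}\,du=2\pi(x-y)$.

This expression decreases with $\mathsf W$, and $G\le(-\Delta_{\rm N})^{-1}$ on functions of mean zero. We may therefore replace $v_Q$ by $(1+C/r_0)(-\Delta_{\rm N}-r^{-2})^{-1}$. The result is a Riemann sum for (\ref{foldy}) over $k\in(\pi/r)\mathbb N_0^3\setminus\{0\}$, with $k^2$ replaced by $k^2-r^{-2}$. After the $u$-integration the summand is radially monotone and $O(\min(k^{-2},k^{-6}))$. So the sum is at least $r^3(I-C/r_0)-Cr^2\log r$. This proves (\ref{bog}).

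\emph{Neutrality.} For $B\subset Q$, the function $1_B-|B|/|Q|$ has mean zero. Hence
\begin{equation}\label{subset}
\big(N_a(B)-N_a|B|/|Q|\big)^2\lesssim N_a(N_++1).
\end{equation}
For balls of radius $s\ge r_0/2$ this gives $R(\sqrt\theta-1)^2\le r^C(g\rho_n(B)^2+N_++1)$. Let $\varpi\ge1/2$, and apply (\ref{bog}) with $\varpi-\frac141_{s\ge r_0/2}$ in place of $\varpi$. If $\theta>2$, use the crude lower bound in (\ref{win2}) instead of (\ref{bog}). In both cases
\[
\TT_n+\VV[\varpi]\ge cr^{-2}N_++r^{-C}R(\sqrt\theta-1)^2-r^C.
\]
This gives the first inequality in (\ref{win2}), and (\ref{win1}) for $\theta>2$.

For $\theta\le2$, average the last bound, with weight $R^{-1/12}$, and (\ref{bog}). The positive multiple of $R(\theta-1)^2$ absorbs the last term of (\ref{bog}). It also controls $Cr^3|\theta-1|$ up to a constant. With (\ref{concave}) we obtain (\ref{win1}), even with $\VV[\varpi]$ in place of $\VV[1]$. Using this for the weight $1-\varpi/2$ gives the upper bound on $\VV[\varpi]$. \qed

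\subsection{Proof of Lemma \ref{lem:apriori}}

For $0\le f\le1$, let $U_f=\sum_{k<l}f(x_k)f(x_l)q_kq_lG(x_k-x_l)$. Put $V_f=G*(f\rho)$, $V=V_1$, and
\[
\KK(V)=\tfrac g2\big(V,-\Delta(1-\lambda^2\Delta)^{-1}V\big).
\]
By Hardy's inequality for the low frequencies, $gs^{-2}\int_{B_s}V^2\lesssim\KK(V)$ for $s\ge\lambda$.

Baxter's inequality \cite{Ba,LSe} bounds the Coulomb energy below by $-C\sum1/\delta_k$. The sum is over the electrons, and $\delta_k$ is the distance to the nearest nucleus. It also holds for $U_f$, since the energy is affine in each charge. Applying it in balls, and using (\ref{balls}) for the function $e^{-|x|/\lambda}$, we obtain it for the potential $e^{-|x|/\lambda}G$. The Lieb--Thirring inequality then gives
\begin{equation}\label{stab}
gU_f\ge\KK(V_f)-Cg(\TT+N)(B_{3s})\qquad\text{if }\supp f\subset B_{2s},\ s\ge\lambda.
\end{equation}

\emph{Global bounds.} Compare the Gibbs state with the vacuum. By (\ref{stab}) and (\ref{entropy}), $\av{\TT+\KK(V)}\lesssim R^{2/3}\av N+L^3$. Moreover,
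\[
\rho(\varphi)^2\lesssim R\,\KK(V)\big(\|\nabla\varphi\|^2+\lambda^2\|\Delta\varphi\|^2\big).
\]
This bounds the nuclei in terms of the electrons, and the electrons are bounded by the Lieb--Thirring inequality. We obtain $\av N\lesssim RL^3$ and $\av{\TT+\KK(V)}\lesssim R^{5/3}L^3$. The same argument, with $\varphi$ a cutoff to a layer of thickness $2L^{9/10}$ at the walls, gives the last assertion of the lemma.

\emph{Making a hole.} Let $s\ge\lambda$. Choose $\chi=0$ on $B_s$ and $\chi=1$ outside $B_{2s}$, such that $\chi$ and $\sqrt{1-\chi^2}$ are smooth. Put $f=\sqrt{1-\chi^4}$ and $n=\chi^2+if$, so that $|n|=1$. The function $u=G*(n\rho)-nV$ satisfies $-\Delta u=2\nabla n\cdot\nabla V+V\Delta n$. Integration by parts gives
\[
2(U_{\chi^2}+U_f-U_1)=\operatorname{Re}\int\bar n\rho\,u=\|\nabla u\|^2-\|V\nabla n\|^2.
\]
For any number $\bar V$ we have $\|\nabla u+\bar V\nabla n\|\lesssim s^{-1}\|V-\bar V\|$. Here and below the norms of $V$ are taken in $L^2(B_{2s})$. So passing to the $\chi$-localized state changes the free energy by at most the mean of
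\begin{multline}\label{hole}
-\TT(B_s)-\KK(V_f)+Cgs^{-2}\|V-\bar V\|\big(\|V\|+\|V-\bar V\|\big)\\
+C(g\TT+R^{2/3}N)(B_{3s})+Cs^3.
\end{multline}
We used the IMS formula, (\ref{stab}) and (\ref{entropy}). The number $\bar V$ may depend on the configuration. In the Gibbs state the mean of (\ref{hole}) is nonnegative.

\emph{Filling the hole.} Take $s=\lambda$, with centre $x_0$. Let $\bar V=(G*\chi^2\rho)(x_0)$. This is the integral of $V$ against a smooth function of integral one supported in $B_{2\lambda}$. It is also the conditional mean of the potential $V'$ that the remaining particles create at $x_0$. Thus $\av{V'^2}\ge\av{\bar V^2}$.

Measure $V'$ weakly, with outcome $y$. Then insert into the hole $m=\lfloor c\lambda|y|\rfloor$ particles whose charge has the opposite sign, in a rotation invariant state. Their own energy is
\[
\lesssim gm^2/\lambda+m^{5/3}/\lambda^2+R^{2/3}m\lesssim gm^2/\lambda+R^{8/3}.
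\]
For small $c$ we thus gain $c'g\lambda\av{\bar V^2}-CR^{8/3}$. The measurement costs at most $CJ(x_0)$, where $J(x_0)=\av{\sum_k(\lambda+|x_k-x_0|)^{-4}}$. The free energy cannot decrease. With (\ref{hole}) we conclude that
\begin{equation}\label{fill}
g\lambda^{-2}\av{\|V\|^2}\lesssim g\lambda^{-2}\av{\|V-\bar V\|^2}+\av{(g\TT+R^{2/3}N)(B_{3\lambda})}+R^{8/3}+J(x_0).
\end{equation}

\emph{Iteration.} Let $\mathfrak a(B)=\av{\TT(B)+g\lambda^{-2}\int_BV^2}$. Take $s=A_0\lambda$, with a large constant $A_0$. Sum (\ref{fill}) over a covering of $B_{s/2}$ by balls of radius $\lambda$.

Split $V=V_f+(V-V_f)$, with $f$ belonging to the radius $s$. The second part is harmonic in $B_s$. By Poincar\'e's inequality and the interior gradient estimate, the oscillation terms in (\ref{fill}) add up to at most $C\av{\KK(V_f)+gs^{-2}\int_{B_s}V^2}$. Both $\KK(V_f)$ and $\TT(B_s)$ are bounded by (\ref{hole}) with $\bar V=0$. Therefore
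\[
\mathfrak a(B_{s/2})\le C(A_0^{-2}+g)\,\mathfrak a(B_{3s})+CR^{2/3}\av{N(B_{3s})}+C_{A_0}\big(R^{8/3}+J(x_0)\big).
\]
For any $\epsilon>0$, we have $R^{2/3}\av{N(B_{3s})}\le\epsilon\,\mathfrak a(B_{5s})+C_{\epsilon,A_0}R^{8/3}$. For the electrons this is the kinetic energy inequality. For the nuclei it follows from $\rho(\varphi)=-\int V\Delta\varphi$, with $\varphi$ a cutoff.

Let $\mathfrak M(d)$ be the supremum of $\mathfrak a(B_{s/2})$ over centres at distance at least $d$ from $\Lambda^c$. Particles farther than $L^{4/5}/2$ from $x_0$ contribute $o(1)$ to $J(x_0)$. Thus, for large $A_0$ and small $\epsilon$,
\[
\mathfrak M(d+L^{4/5})\le\tfrac12\mathfrak M(d)+CR^{8/3}.
\]
The global bounds give $\mathfrak M(0)\le R^CL^5$. Iterating, $\mathfrak M(L^{9/10}/2)\lesssim R^{8/3}$, and so $\av{N(B_\lambda)}\lesssim R^2$ in the interior.

This holds for every admissible $W$. Apply Lemma \ref{lem:tilt} with $X=N(\varphi)$, where $\varphi$ is a smooth cutoff to $B_\lambda$. It gives $\av{e^{N(B_\lambda)}}\le e^{CR^2}$, and hence regularity. The bound $e_i\le R^C$ follows from the bounds on $\TT$, $V$ and the moments of $N$, together with Hardy's inequality. \qed

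\subsection{Proof of Lemma \ref{lem:el}}

Choose smooth $\chi,\chi'$ with $\chi^2+\chi'^2=1$, where $\chi=1$ within $\ell/5$ of the block $i$ and $\chi=0$ beyond $\ell/2$. Replace $\psi$ by $\chi\psi+\chi'\psi^{(0)}$, where $\psi^{(0)}$ is an independent free Fermi sea. This does not change the quantities to be estimated. Let $\xi$ be a vector representing the new state, let $P$ be the Fermi projection, and let $P+\gamma$ be the new one-particle density matrix.

The IMS formula and (\ref{bly}), applied to $w_j\chi'^2$, give
\begin{equation}\label{exc}
\mathfrak X:=\Tr|p^2-k_F^2|(P^\perp\gamma P^\perp-P\gamma P)=\int\chi^2\av{h_e}+O(R\ell)\lesssim\ell^3e.
\end{equation}
The momentum density of $\gamma$ is $O(\ell^3)$. Splitting at the optimal energy, we find for the number of excitations
\[
\mathfrak N:=\Tr(P^\perp\gamma P^\perp-P\gamma P)\lesssim\ell^3(k_Fe)^{1/2}.
\]
Since $0\le P+\gamma\le1$, we also have $\Tr\gamma^2\le\mathfrak N$.

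\emph{Decomposition of the density.} Let $R^{-30}\le s\lesssim\LL\lambda$ and $|f|\le1_B$, where $B=B_s(y)$. Put $p_s=\LL^2R^{2/3}/s$. Divide the momenta $|p|\le p_s$ into $O(\log R)$ shells. The shell $0$ is $|p^2-k_F^2|\le1/R$, and the shell $j\ge1$ is $2^{j-1}/R<|p^2-k_F^2|\le2^j/R$. The momenta $|p|>p_s$ form a last shell, with field $\psi_h$.

In $\rho_e(f)=\int f(\psi^*\psi-R)$, split both fields into shells, and into the parts inside and outside the Fermi ball. This gives
\[
\rho_e(f)=\mathsf B+\mathsf B^*+\mathsf Z,\qquad\mathsf Z=\int f\psi_h^*\psi_h.
\]
Here $\mathsf B$ collects the terms in which the factor from the higher shell annihilates a particle outside, or a hole inside, the Fermi ball. Among the terms with two equal shells, $\mathsf B$ receives the pair annihilation term and half of the particle and hole number terms. In particular, $\mathsf B$ and $\mathsf Z$ annihilate the Fermi sea.

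The field restricted to the shells $\le j$ is a bounded operator at each point, with squared norm $\lesssim p_s2^j/R$. By (\ref{exc}), the shell $j\ge1$ contains $\lesssim R2^{-j}\mathfrak X$ excitations. In each term of $\mathsf B$, we estimate the factor from the lower shell by its norm. In the shell $0$ we estimate both factors in this way. Then
\[
\int w_i\|\mathsf B\xi\|^2dy\la s^6p_s\ell^3e.
\]

In $\mathsf Z$, write the factor $\psi_h^*$ as $\psi^*$ minus the low momentum part. The latter is treated as before. For the former we use
\[
\Big\|1(N_0(B)\le n)\int f\psi^*\psi_h\xi\Big\|^2\le n\int_B\|\psi_h(x)\xi\|^2dx,\qquad n=\LL^4R^2.
\]
The part with $N_0(B)>n$ is negligible by regularity. Indeed, $\mathsf Z$ changes $N_0(B)$ by at most one, and $\mathsf Z(N_0(B)+1)^{-1}$ has norm at most $R^C$. Since $\int\|\psi_h\xi\|^2\lesssim\mathfrak X/p_s^2$, we arrive at
\begin{equation}\label{small}
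\int w_i\big(\|\mathsf B\xi\|^2+\|\mathsf Z\xi\|^2\big)dy\la\ell^3R^{2/3}s^5e.
\end{equation}
The majorant of the integrand that we have used does not depend on $f$.

\emph{Proof of (b).} Up to a constant, $\mathsf B$ is the second quantization of an operator $b$. So
\[
\|\mathsf B^*\xi\|^2=\|\mathsf B\xi\|^2+\Tr(P+\gamma)[b,b^*].
\]
The operator $b$ is a sum of $O(\log R)$ terms $\Pi f\Pi'$, where $\Pi,\Pi'$ are momentum projections that do not depend on $f$. For each of them, $\Tr(P+\gamma)\Pi1_B\Pi$ is at most $CRs^3+2\Tr\gamma P^\perp\Pi1_B\Pi P^\perp$. The last trace integrates over $y$ to at most $Cs^3\mathfrak N$. With (\ref{small}) this proves (b).

\emph{Proof of (a).} The last term of $h_1$ contributes $O(\ell^3/r_0)$. Now let $f=1_B$.

The radii $s<R^{-30}$ produce a pair potential bounded by $CR^{-15}g|x|^{-3/2}$. In a unit cube, Hardy's inequality gives $\sum_{k\ne l}|x_k-x_l|^{-3/2}\lesssim\TT+N^5$. So these radii contribute at most $\ell^3(1+e)/R$.

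For the mixed term, note that $\rho_n(B)$ commutes with $\mathsf B$. Hence
\[
|\av{\rho_n(B)\rho_e(B)}|\le\|\rho_n(B)\xi\|\,(2\|\mathsf B\xi\|+\|\mathsf Z\xi\|).
\]
By (\ref{win2}) with $\varpi=(s/r_0)1_{s\ge R^{-30}}$,
\[
g\int_{R^{-30}}^{r_0}s\,\nu(s)\,ds\int w_i\av{\rho_n(B)^2}dy\la r_0\ell^3(1+e).
\]
By (\ref{small}) and the Schwarz inequality, the mixed term is $\la r_0R^{-1/6}\ell^3(1+e)$.

For the electronic term with $s\le R^{-2/3}$, write $\av{\no{N_0(B)^2}}=\iint_{B^2}\|\psi(x)\psi(x')\xi\|^2$. The momenta $|p|\lesssim k_F$ contribute $O(R^2s^6)$. The other terms are bounded as in (\ref{small}), with the norm on the lower shell. Thus these radii contribute $\la R^{-1/3}\ell^3(1+e)$.

Finally let $s\ge R^{-2/3}$. The number $\Tr P[b,b^*]$ is the variance of $\rho_e(B)$ in the Fermi sea. The operators $O=\int w_i[b,b^*]\,dy$ and $O=\int w_i1_B\,dy$ have momentum kernels bounded by $Cs^3|\hat w_i(p-p')|$. Hence $\|O\|\lesssim s^3$ and $\|POP^\perp\|_{\rm HS}\lesssim s^3k_F\ell$. It follows that
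\[
|\Tr O\gamma|\lesssim s^3(\mathfrak N+k_F^2\ell^2)\lesssim s^3\ell^3R^{1/6}(1+e).
\]
With (\ref{small}) and $\av{\rho_e(B)^2}_0\lesssim Rs^3$, we obtain
\[
\Big|\int w_i\big(\av{\no{\rho_e(B)^2}}-\av{\no{\rho_e(B)^2}}_0\big)dy\Big|\la\ell^3\big(R^{5/6}s^4+R^{2/3}s^5+R^{1/6}s^3\big)(1+e).
\]
Integration against $g\nu(s)\,ds$ gives $\la R^{-1/6}\ell^3(1+e)$. \qed

\subsection{Proof of Lemma \ref{lem:interface}}

Divide space into \emph{cells} of side $r/10$. Let $n,n'$ be the numbers of nuclei of one species in two cells of a window. Let $c_k$ be the annihilation operators of an orthonormal basis of the first cell, and $c_k'$ their translates to the second.

The Schwarz inequality with the weight $((n'+1)/(n+1))^{1/4}$ shows that $\operatorname{Re}\sum c_k^*c_k'\le\sqrt{(n+1)(n'+1)}$. Therefore
\[
\big(\sqrt{n+1}-\sqrt{n'+1}\big)^2\le\sum_k(c_k-c_k')^*(c_k-c_k')+2\le2N_++2.
\]
Let $u_a(x)$ interpolate the cell values $\big(gz_a(n+1)(10/r)^3\big)^{1/2}$. Put $W=\min(u_1^2,u_2^2)+|1-u_1^2-u_2^2|$, and let $\Omega$ be the cube of side $4\ell$ concentric with the block $i$. Define the random variable
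\[
\mathcal G=\ell^{-3}\int_\Omega\big(R|\nabla u|^2+W\big)+\sum_{a}\sum_{|j-i|\le1}\Big|m_{a,j}-\ell^{-3}\int w_ju_a^2\Big|.
\]
By (\ref{win1}) and (\ref{subset}), $\av{\mathcal G}\lesssim\sum_{|j-i|\le3}e_j$. Here the interpolation errors, and the differences between cells and windows, have mean $O(R^{-1/4}(1+\sum e_j))$.

It remains to show that $\beta_i\ne0$ implies $\mathcal G\gtrsim\sigma$. Since $\sigma\le\tau$, we may assume $\mathcal G\le c\tau$ with $c$ small. Then $m_{1,i}+m_{2,i}>3/4$, so $\int_\Omega u_a^2\gtrsim\tau\ell^3$ for both species. Pointwise,
\[
u_2^2\lesssim1(u_2\ge\tfrac12)+W,\qquad u_1^2\lesssim1(u_2\le\tfrac14)+W.
\]
Hence both $\{u_2\ge1/2\}$ and $\{u_2\le1/4\}$ have volume $\gtrsim\tau\ell^3$ in $\Omega$. Between these two levels, $W\ge1/16$. The coarea formula and the isoperimetric inequality give
\[
\tau^{2/3}\ell^2\lesssim\int_\Omega|\nabla u_2|\sqrt W\le R^{-1/2}\ell^3\mathcal G.
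\]
This is the required bound. \qed

\subsection{Proof of Lemma \ref{lem:glue}}\label{ss:glue}

We construct a trial state. The nuclei are cut in two thin strips, and the region between the strips is filled with a new condensate. The electrons are joined on the much larger scale $\ell$. Finally the remaining charge is screened. We describe the construction near $\DD$; the corresponding objects near $\DD'$ carry a prime.

The construction involves random choices and measurements. The trial state is the resulting mixture, and all bounds are meant after averaging. All operations together form an isometry acting on a purification of $\omega\otimes\omega'$. We identify each observable, old or new, with the vector it produces in the final space. Norms of densities and fields are then mean square norms, and the triangle inequality applies whether or not the observables commute.

Let $d(x)$ be the distance from $x$ to $\DD$ in the maximum norm, minus a number chosen uniformly in $[5.1\ell,5.2\ell]$. The surface $\{d=0\}$ consists of boundedly many rectangles per block. From any of its points, $d$ can be increased at unit rate by moving towards the centre of the block. On average, an integral over $\{|d|\le u\}$ is at most $Cu/\ell$ times the integral over the blocks in $\partial$. We put
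\[
\hat H(x)=r^{-3}\av{H_{Q(x)}}_\omega+C/r_0\ge0.
\]
In particular,
\begin{equation}\label{strip}
r^C\LL R^{1/3}\int_{|d|\le Cr}(1+\hat H)\le\CC.
\end{equation}

\paragraph{Step 0. Moving charges.} Let $\|f\|_{(u)}^2=(f,(-\Delta+u^{-2})^{-1}f)$. We need three facts. First, formula (\ref{balls}) with $u$ in place of $r_0$ gives
\begin{equation}\label{n1}
\|f\|_{(u)}^2\lesssim\int_0^us^{-5}ds\int|f(B_s(y))|^2dy.
\end{equation}
Second, the trace inequality gives
\begin{equation}\label{n2}
\|f\|_{(u)}^2\lesssim uu'\|f\|_2^2\qquad\text{if }\supp f\subset\{|d|\le u'\},\quad u'\lesssim u\le\ell.
\end{equation}
Third, let $j_k$ be a smooth partition of unity on the scale $u$. Let $b_k\lesssim u^{-3}$ be probability densities supported within $Cu$ of $\supp j_k$. Then
\begin{equation}\label{n3}
f-\sum_kf(j_k)b_k=\dv\tilde E,\qquad\|\tilde E\|_2^2+u^{-1}\sum_k|f(j_k)|^2\lesssim\|f\|_{(u)}^2.
\end{equation}
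Indeed, $j_kf-f(j_k)b_k$ is a functional on $H^1$ modulo constants, over a cube that contains both supports. By Poincar\'e's inequality, its norm is at most a local $H^{-1}$ norm of $f$. The squares of these local norms add up to at most $C\|f\|^2_{(u)}$. The field $\tilde E$ is supported in these cubes.

\paragraph{Step 1. The condensate wave function.} To each cell $Z$ meeting $\{-4r\le d\le2\ell\}$, assign a cell $Z^*\subset\{d>3r\}$ within distance $Cr$. Measure the constant modes of both species in each $Z^*$, using the resolution of the identity by coherent states. Multiply the outcome for the species $a'$ by $(gz_{a'}/|Z^*|)^{1/2}$, and call the result $\zeta_Z\in\mathbb C^2$.

The moments of the outcomes are the antinormal ordered moments of the modes. The squared modulus of an outcome, given the occupation number $m$, has the Gamma distribution with parameter $m+1$. Using (\ref{win1}), (\ref{win2}) and (\ref{subset}) along a bounded chain of windows, we get for neighbouring cells $Z,\tilde Z$
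\begin{equation}\label{het}
Rr^{-2}\av{|\zeta_Z-\zeta_{\tilde Z}|^2}\lesssim\hat H_Z,\qquad R\av{(|\zeta_Z|-1)^2}\le r^C(1+\hat H_Z).
\end{equation}
Here $\hat H_Z$ is the average of $\hat H$ within distance $Cr$ of $Z$.

Retract the $\zeta_Z$ to the closed unit ball, and interpolate them to a smooth function with components $(\zeta_a,\zeta_b)$. Let $\alpha_1$ decrease from $1$ to $0$ on $\ell\le d\le2\ell$, and let $\alpha_2$ do so on $R^{1/2}\le d\le2R^{1/2}$. On $\{d,d'\ge-4r\}$ put
\[
\Phi^0=\alpha_1(\zeta_a,\alpha_2\zeta_b)+\alpha_1'(\zeta_a',\alpha_2'\zeta_b')+(1-\alpha_1-\alpha_1')(1,0).
\]
Then $|\Phi^0|\le1$ and $\int(R|\nabla\Phi^0|^2+|\Phi_b^0|^2)\lesssim\CC$. The terms $\av{m_{b,i}}/K$ in $\CC$ arise here, from the layer of thickness $R^{1/2}=\ell/K$.

Following \cite{HKL}, choose $o=(o_a,o_b)$ uniformly in $\{|o_a|\le1/2,\ |o_b|\le1/K\}$. Let $\Phi$ be the projection of $\Phi^0$ from the point $o$ onto the unit sphere. It is Lipschitz for almost every $o$, and
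\[
|\nabla\Phi|\lesssim\frac{|\nabla\Phi^0|}{|\Phi^0-o|},\qquad|\Phi_b|\lesssim\frac{|\Phi_b^0|+1/K}{|\Phi^0-o|},\qquad|\Phi-\Phi^0|\lesssim1-|\Phi^0|.
\]
The average of $|\Phi^0-o|^{-2}$ over $o$ is $O(\log K)$. Hence
\begin{equation}\label{GL}
\int\big(R|\nabla\Phi|^2+|\Phi_b|^2\big)\la\CC.
\end{equation}
The wave function with components $\varphi_{a'}=(R/z_{a'})^{1/2}\Phi_{a'}$ has charge density exactly $R$.

\paragraph{Step 2. Cutting the nuclei.} Let $\chi$ decrease from $1$ to $0$ on $-r\le d\le0$. Localize the nuclei of $\omega$ with $\chi$ and those of $\omega'$ with $\chi'$. Then apply the Weyl displacement by $(1-\chi-\chi')\varphi$.

On $\{-4r\le d\le2r\}$, which contains no measured cell, put $\mathsf b=\psi_{a'}-\varphi_{a'}$; we suppress the index of the species. The new normal ordered moments there are those of $\varphi+\chi\mathsf b$. Write $N_{\mathsf b}(B)=\int_B\mathsf b^*\mathsf b$. By (\ref{win1}) and (\ref{het}),
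\[
\av{N_{\mathsf b}(Z)}\le r^C(1+\hat H_Z).
\]

Let $X(f)=\sum z\int f(\bar\varphi\mathsf b+\varphi\mathsf b^*)$ and $Y(f)=\sum z\int f\mathsf b^*\mathsf b$. The old charge is $\rho_n(f)=X(f)+Y(f)$. In normal ordered products, the new charge is $X(\chi f)+Y(\chi^2f)$. For $|f|\le1_B$ we have $X(f)^2\lesssim R|B|(N_{\mathsf b}(B)+1)$ and $Y(f)^2\le Y(1_B)^2$. Therefore
\begin{equation}\label{dagger}
\av{\rho_n(f)^2}_{\rm new}\lesssim\av{\rho_n(B)^2}_\omega+R|B|\av{1+N_{\mathsf b}(B)}\qquad\text{if }R|B|\ge1.
\end{equation}
For smaller balls we bound the pair density of $\chi\psi_{a'}+(1-\chi)\varphi_{a'}$ pointwise. This gives
\[
\av{\no{\rho_n(B)^2}}_{\rm new}\le C\av{\no{\rho_n(B)^2}}_\omega+C'R|B|\av{N(B)+R|B|}_\omega.
\]

Integrate these bounds against $g\nu(s)\,ds$, and use (\ref{win2}) for the two ranges of $s$. The kinetic energy density is at most $C(|\nabla\varphi|^2+\nabla\psi_{a'}^*\nabla\psi_{a'}+\mathsf b^*\mathsf b)$. By (\ref{strip}) and (\ref{GL}), the windows that meet $\{-r\le d\le0\}$ contribute $\la\CC$ to $\int h_n$. So do the windows in $\{0\le d\le5r\}$, where the state is coherent.

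\paragraph{Step 3. The new condensate.} Let $\Omega=\{d>5r,\ d'>5r\}$. Foldy's state for the species $a$ is the centred Gaussian state with normal and anomalous covariances $\gamma_0,\alpha_0$, where
\[
\hat\gamma_0=\tfrac14(\mathsf s+\mathsf s^{-1}-2),\qquad\hat\alpha_0=\tfrac14(\mathsf s-\mathsf s^{-1}),\qquad\mathsf s(k)=k^2(k^4+2z_a/\kappa_a)^{-1/2}.
\]
Both kernels are $O((1+|x|)^{-1})$, and $\gamma_0+\alpha_0$ decays rapidly. A direct computation gives
\begin{equation}\label{foldy2}
-\kappa_a\Delta\gamma_0(0)+z_a\int G\,(\gamma_0+\alpha_0)=I_a.
\end{equation}
Let $\chi_\Omega$ vanish outside $\Omega$ and equal $1$ where $d,d'\ge6r$. Before the displacement of Step 2, replace the vacuum in $\Omega$ by Foldy's state, localized with the function $\chi_\Omega\Phi_a$. Its charge density $\rho_{\rm F}$ is $O(1)$.

The condensate must also follow the density fluctuations of the electrons. To arrange this we first fix the cutoffs for the electrons. In each block $j$ at distance at least $6$ from $\DD\cup\DD'$, let $0\le u_j\le1/2$ be a smooth bump of fixed shape, supported in the central cube of side $\ell/3$. Put $\chi_j^2=\eta*\eta*u_j$. Complete these functions to a partition of unity, smooth on the scale $\ell$:
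\[
\chi_e^2+\chi_e'^2+\chi_*^2+\sum_j\chi_j^2=1.
\]
We take $\chi_e=1$ within distance $5.3\ell$ of $\DD$ and $\chi_e=0$ beyond $9\ell$, and likewise for $\chi_e'$.

Let $\vartheta_0=1$ for $|d|\le2r$ and $\vartheta_0=0$ for $|d|\ge3r$. Put $\vartheta=(1-\vartheta_0)1_{d<0}$. With $\rho_n^{\rm new}$ the new nuclear charge, define
\[
\varrho_n=\vartheta_0\,\eta*\rho_n^{\rm new},\quad\varrho_e=\eta*(\chi_e^2\rho_e)-\vartheta\,\eta*\rho_e,\quad\varrho=\varrho_n-\varrho_e+\varrho_n'-\varrho_e'+\eta*\rho_{\rm F}.
\]
The density $\varrho$ is a function of the positions of the electrons and of the nuclei outside $\Omega$. With $\lambda'=\LL\lambda$, we claim
\begin{equation}\label{slave}
g\|\varrho\|^2_{(\lambda')}\la\CC.
\end{equation}
For $\varrho_n$ this follows from (\ref{n2}), (\ref{dagger}), (\ref{win2}) and (\ref{strip}). For $\varrho_e$ it follows from (\ref{n1}) and Lemma \ref{lem:el}(b), because
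\[
g\int_{r_0}^{\lambda'}s^{-5}(Rs^3+R^{2/3}s^5e)\,ds\la r_0^{-1}+e.
\]
The radii $s<r_0$ contribute no more, since $\varrho_e$ is mollified. The term $\rho_{\rm F}$ contributes $O(g\lambda'^2)$ per unit volume.

Apply (\ref{n3}) to $\varrho$ on the scale $\lambda'$. Take $b_k=j_k/\int j_k$ if $\supp j_k\subset\Omega$, and otherwise a nearby smooth bump of size $\lambda'$ in $\Omega$. Put
\[
n_0=R-\sum_k\varrho(j_k)b_k,\qquad n=\max(n_0,R^{2/3}).
\]
By (\ref{n3}) and (\ref{slave}),
\begin{equation}\label{nbound}
\int\big(|n_0-R|^2+\lambda'^2|\nabla n_0|^2\big)\la R^{1/3}\CC.
\end{equation}
Moreover, $n$ is at most $CR$ plus a multiple of a local average of the electron densities. So $n\le\LL R$, up to negligible contributions.

Now apply the further Weyl displacement by $(\sqrt{n/R}-1)\varphi$, which is supported in $\Omega$. It is a unitary operator, controlled by the positions of the other particles.

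It increases the kinetic energy of a controlling particle at $x_l$ as follows. Its momentum acquires the term $\pm i(\psi^*(f)-\psi(f))$, formed with the nuclear fields and $f=\nabla_{x_l}\sqrt{n/R}\,\varphi$. This term has mean zero, since $f$ is a real multiple of $\varphi$. Its variance is $\lesssim\lambda'^2\|f\|^2$, since $\hat\gamma_0\lesssim k^{-2}$. As $n\ge R^{2/3}$, we have $\|f\|^2\lesssim R^{-2/3}\lambda'^{-3}$, with an additional factor $\lambda'^{-2}$ if $x_l$ is outside the strips. The total increase is therefore $\lesssim\CC$.

Given the controlling positions, the nuclear state in a window that meets $\Omega$ is Gaussian. Its mean charge is $n-R+\rho_{\rm F}$. The normal ordered covariance of its charge is
\begin{equation}\label{cov}
2z_aR\,J(x)J(y)(\gamma_0+\alpha_0)(x-y)+O\big((1+|x-y|)^{-2}\big),\qquad J=\chi_\Omega|\Phi_a|^2\sqrt{n/R}.
\end{equation}
By (\ref{foldy2}), the leading terms in $H_Q$ cancel. What remains of the mean of $h_n$ is at most a constant times the window average of
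\[
r_0^{-1}+t_a+(1-\chi_\Omega)+|\Phi_b|^2+(n+1)|\nabla\Phi|^2+|\nabla\sqrt n|^2+|n/R-1|+gr_0^2(n-R)^2.
\]
By (\ref{GL}) and (\ref{nbound}), its integral is $\la\CC$.

\paragraph{Step 4. The remaining charge.} Let
\[
\rho^\sharp=\rho_n^{\rm new}-\chi_e^2\rho_e-\chi_e'^2\rho_e'.
\]
This will be the total charge, apart from the fluctuations of the new electrons. If $E,E'$ are the fields of $\omega,\omega'$, the definitions give
\begin{align*}
\eta*\rho^\sharp&=\dv(\vartheta E+\vartheta'E')+f,\\
f&=-\nabla\vartheta\cdot E-\nabla\vartheta'\cdot E'+\big[\varrho+\eta*(n_0-R)\big]+\eta*(n-n_0)+f_0.
\end{align*}
Here $f_0$ is $1-\vartheta-\vartheta_0-\vartheta'-\vartheta_0'$ times the mollified fluctuation of the new nuclei about their conditional mean. We claim that
\begin{equation}\label{res}
g\|f\|_{(\ell)}^2\la\CC.
\end{equation}

For $\nabla\vartheta\cdot E$, (\ref{n2}) gives $Cg(\ell/r)\int_{|d|\le3r}|E|^2$, whose average is $\lesssim\CC$. The bracket is covered by (\ref{n3}), with $\eta*b_k$ in place of $b_k$, and (\ref{slave}).

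Split $f_0$ into the part from $\Omega$ and the part from the coherent layers next to it. Their covariances are bounded by (\ref{cov}) plus the Poisson term. We integrate them against the screened kernel, which is $O((r_0+|x-y|)^{-1})$. This gives $\lesssim r_0^{-1}+g\log\ell$ per unit volume.

It remains to treat $n-n_0$. At distance more than $C\lambda'$ from the strips we have $n_0\ge-C$, since $\varrho_e+\varrho_e'\ge-R$ there. So in this region $|n-n_0|\lesssim R^{-1/3}|n_0-R|$. By (\ref{nbound}), the contribution is $\la K^2R^{-1/3}\CC$.

Near the strips, $|n-n_0|\lesssim|n_0-R|\,1(|n_0-R|>R/2)$. By regularity, the part of $n_0-R$ that comes from $\varrho_n$ and $\rho_{\rm F}$ is $O(R/\LL)$ in every moment. Up to a negligible term, $|n-n_0|$ is therefore $\lesssim\sum_k|\varrho_e(j_k)|b_k$. By (\ref{n2}), this contributes at most
\[
Cg\,\ell\,\lambda'^{-5}\int_{|d|\le C\lambda'}\Upsilon_{C\lambda'}.
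\]
Its average is $\la\CC$ by Lemma \ref{lem:el}(b). This proves (\ref{res}).

For $q=\sum_jc_ju_j$ define
\[
\mathcal J(q)=\tfrac g2\|\nabla G*\eta*(\rho^\sharp+q)\|_2^2+K^2\|q\|_2^2.
\]
Apply (\ref{n3}) to $f$, with the partition $w_j$ and the normalized bumps $\eta*u_j$. We obtain a vector valued $q$ and a field $\tilde E$, supported in $\SSS$, such that
\[
\eta*(\rho^\sharp+q)=\dv(\vartheta E+\vartheta'E'+\tilde E),\qquad g\|\tilde E\|_2^2+K^2\|q\|_2^2\la\CC.
\]
Among all fields with a given divergence, the gradient field has the least norm. Since $\mathcal J$ is quadratic, its minimizer $q_*$ is a fixed linear function of $\rho^\sharp$. It is also optimal among vector valued $q$. Hence
\begin{equation}\label{J}
\av{\mathcal J(q_*)}\le\frac g2\sum_{i\in\DD}\int w_i\av{|E|^2}_\omega+\frac g2\sum_{i\in\DD'}\int w_i\av{|E|^2}_{\omega'}+\LL^C\CC.
\end{equation}

\paragraph{Step 5. Screening, and the new electrons.} Let $q_m$ be an orthonormal basis for the quadratic part of $\mathcal J$. It has at most $|\SSS|$ elements. The coordinates of $q_*$ are $-\rho^\sharp(f_m)$, where $f_m=\frac g2G*\eta*\eta*q_m$. These observables commute. Measure them weakly, and let $q=\sum c_ju_j$ be the outcome. Then
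\[
\av{\mathcal J(q)}\le\av{\mathcal J(q_*)}+|\SSS|.
\]

By Bessel's inequality, $\sum_m(f_m^2+|\nabla f_m|^2)\lesssim g/r_0$ pointwise. So near $\SSS$ the measurement costs $O(1/r_0)$ per unit volume. Away from the bumps the $f_m$ are harmonic, and $\|\nabla f_m\|_2^2\le g$. By the mean value property, the numbers
\[
k_i=CR\ell^3\sup_{x\in\text{block }i}\sum_m|\nabla f_m(x)|^2,\qquad i\notin\SSS,
\]
have the properties stated in the lemma. The measurement costs at most $\sum k_in_i$ outside $\SSS$.

Next replace the electron field by
\[
\chi_e\psi+\chi_e'\psi'+\chi_*\psi^{(*)}+\sum_j\chi_j\psi^{(j)},
\]
where the added fields are independent free Fermi seas. Let $\omega^0$ be the state obtained when they all have density $R$.

By the IMS formula, the mean of $h_e$ in $\omega^0$ is that of $\chi_e^2h_e+\chi_e'^2h_e'$, up to $O(K^{-2})$ per unit volume. By (\ref{bly}) and Steps 2 and 3, the integral of $h_e+h_n$ against $\sum_{i\in\SSS}w_i$ is thus $\la\CC$. The state $\omega^0$ is regular near $\SSS$, because its ingredients are. So Lemma \ref{lem:el}(a) gives the same bound for $h_1$. On $\DD$ and $\DD'$ these three terms are unchanged, apart from the cost of the measurement.

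By Wick's rule, the pair density of $\omega^0$ is that of $\rho^\sharp$ plus exchange terms. For a positive definite potential the exchange terms are nonpositive. So the field energy of $\omega^0$ is at most $\av{\mathcal J(0)}$, up to a self-energy of $O(1/r_0)$ per unit volume of $\SSS$.

To obtain the trial state $\omega''$ we add the charge $\eta*\eta*q=\sum c_j\chi_j^2$, as follows.
\begin{itemize}
\item If $c_j<0$, we give the sea $\psi^{(j)}$ the density $R+|c_j|$ instead of $R$. This increases $\int h_e$ by at most $C\ell^3(c_j^2/k_F+|c_j|)$. The additional exchange energy is nonpositive.
\item If $c_j>0$, we displace the field $\psi_1$ by $(c_j/z_1)^{1/2}\chi_je^{i(k\cdot x+u)}$. Here $k$ is a standard Gaussian vector and $u$ a uniform phase, chosen independently for each $j$. The one-particle energy increases by at most $Cc_j\ell^3$. The exchange term has the integrable kernel $G(x)e^{-|x|^2/2}$, so it is at most $Cgc_j$ times the number of nuclei in the block.
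\end{itemize}
By regularity and the Schwarz inequality, these costs together are at most
\[
K^2\av{\|q\|_2^2}+CK^{-2}\ell^3|\SSS|.
\]
The direct Coulomb energy of the added charge is
\[
g(\rho^\sharp,G*\eta*\eta*q)+\tfrac g2\|\nabla G*\eta*\eta*q\|_2^2\le\mathcal J(q)-\mathcal J(0)-K^2\|q\|_2^2.
\]
Adding all terms and using (\ref{J}), we find
\[
\av{H_t}_{\omega''}\le\av{H_t}_{\omega'}-\EE_{\omega'}(\DD\cup\SSS)+\EE_\omega(\DD)+\LL^C\CC+\sum_{i\notin\SSS}k_in_i.
\]

\paragraph{Step 6. The entropy.} All operations except the last measurement act outside $\DD\cup\DD'$. So the restriction of $\omega''$ to $\DD\cup\DD'$ is a mixture of gauge transforms of $\omega_\DD\otimes\omega'_{\DD'}$. By concavity and the triangle inequality,
\[
S(\omega'')\ge S(\omega_\DD)+S(\omega'_{\DD'})-S(\omega''_\SSS).
\]
The kinetic energy and the particle number of $\omega''$ in $\SSS$ are $\la R^{5/3}\ell^3|\SSS|+R\,\CC$. Since $T\le R^{-7/4}$, (\ref{entropy}) gives $TS(\omega''_\SSS)\le\CC$. The lemma now follows from $F(H_t)\le F_t(\omega'')$. \qed

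\end{document}
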